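\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\renewcommand{\thesection}{\Roman{section}}
\numberwithin{equation}{section}
\newtheorem{Th}{Theorem}[section]
\newtheorem{Prop}{Proposition}[section]
\newtheorem{Co}{Corollary}[section]
\newtheorem{Lm}{Lemma}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\ep}{\varepsilon}
\newcommand{\La}{\Lambda}
\newcommand{\p}{\partial}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\dv}{\operatorname{div}}

\begin{document}
\title{The Lawson Surface of Genus Two as the Next Step\\ in the Minmax Hierarchy of the Three-Sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent{\bf Abstract:} {\it In a minmax hierarchy, the topology of the set of solutions of one minmax problem defines the next problem. We compute the step which follows the Clifford torus in the round three-sphere. The seven parameter families of surfaces of genus at most two which fill a non trivial loop of Clifford sweepouts have width equal to the area of the Lawson surface $\xi_{2,1}$. No symmetry is imposed on these families. The width is identified by an analogue of Urbano's theorem: $\xi_{2,1}$ is the only embedded minimal surface of genus two and Morse index at most eight.}

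\medskip
\noindent{\bf Math. Class. 53A10, 49Q05, 58E12, 58J50}

\section{Introduction}

Minmax methods produce minimal surfaces in great generality, but they seldom tell which surface has been produced. In the round sphere $S^3$, one parameter sweepouts give the equator. Marques and Neves \cite{MN} discovered that five parameter sweepouts give the Clifford torus, and deduced the Willmore conjecture. They could recognize the torus because Urbano \cite{Urb} had characterized it by its Morse index.

Rivi\`ere \cite{Riv} proposed to view these as the first steps of a {\it minmax hierarchy}. One takes a non trivial cycle in the space of solutions of a minmax problem, attaches a sweepout to each of its points, and fills in the resulting family. He asked which surfaces come after the Clifford torus, and expected their index to be at most $8$. In this work we identify the surface given by the lowest new class. We work with the area, in the Simon--Smith setting, and as in \cite{Riv} we bound the topology of the competitors.

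Write $x=(z,w)\in S^3\subset{\mathbb C}^2$, with $z=x_1+ix_2$ and $w=x_3+ix_4$, and let $|\Sigma|$ be the area of $\Sigma$. A {\it family of genus at most $g$} is a collection $(\Sigma_y)_{y\in Y}$ of closed sets which are boundaries mod $2$, indexed by a compact manifold, with two properties:
\begin{itemize}
\item[i)] it is continuous for the flat and varifold topologies;
\item[ii)] away from a bounded number of points, each slice of positive area is a smooth embedded surface of genus at most $g$ which depends continuously on $y$ in $C^\infty_{loc}$.
\end{itemize}
The families {\it isotopic} to it are the $(\psi_y(\Sigma_y))$, where $y\mapsto\psi_y\in\mathrm{Diff}(S^3)$ is homotopic to the constant map $\mathrm{id}$. Its {\it width} is the infimum of $\max_y|\psi_y(\Sigma_y)|$.

For $b\in{\mathbb C}$ with $|b|\le1$ and $a\in\R P^5$ let
\begin{equation}\label{quad}
q_b:=2x_1x_2+\re(b\,w^2),\qquad G_{a,b}:=a_5\,q_b+\sum_{i=1}^4a_ix_i+a_0,\qquad T_{a,b}:=S^3\cap\{G_{a,b}=0\}.
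\end{equation}
When $|b|=1$, the set $\{q_b=0\}$ is a Clifford torus and $a\mapsto T_{a,b}$ is a five parameter sweepout through it. The Clifford tori form a manifold ${\mathcal C}\simeq\R P^2\times\R P^2$. As $b$ goes around $S^1$ we obtain the only non trivial class in $\pi_1({\mathcal C})$ which does not exchange the two sides of the torus.

Let $\mathrm{Sweep}_2$ be the set of families of genus at most two, indexed by a compact $7$-manifold $Y$ with $\p Y=\R P^5\times S^1$, whose restriction to $\p Y$ is isotopic to $(T_{a,b})$. Our main result is the following.

\begin{Th}\label{main}
The set $\mathrm{Sweep}_2$ is not empty and
\[
{\mathcal W}_2:=\inf_{(\Sigma_y)\in\mathrm{Sweep}_2}\ \max_{y\in Y}|\Sigma_y|\ =\ |\xi_{2,1}|,
\]
where $\xi_{2,1}$ is the minimal surface of genus two constructed by Lawson \cite{Law}.
\end{Th}

Kapouleas and Wiygul \cite{KW1} proved that $\xi_{2,1}$ has index $7$. The part of Urbano's theorem is played here by a converse.

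\begin{Th}\label{index}
A closed embedded minimal surface of genus two in $S^3$ with Morse index at most $8$ is congruent to $\xi_{2,1}$.
\end{Th}

\begin{Co}\label{gap}
Let $L$ be the width of a family of genus at most two with at most $8$ parameters. If $2\pi^2<L<8\pi$, then $L=|\xi_{2,1}|$.
\end{Co}

The families we use are close to those of Chu and Li \cite{CL} and of Chu, Li and Wang \cite{CLW}, who produce minimal surfaces of genus one and two in positively curved three-spheres. Ko and Shao \cite{KoS} obtain the critical catenoid from a free boundary family in the ball. The characterizations of $\xi_{2,1}$ in \cite{KW2,EP} assume a prescribed group of symmetries. Carlotto \cite{Car} excluded embedded minimal surfaces of index six, showed that those of index seven have genus two or three, and conjectured that $\xi_{2,1}$ is the only one. Theorem~\ref{index} settles his conjecture in genus two. The case of genus three is left open.

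The paper is organized as follows. In section II we compare the Jacobi operator with the Dirac operator. Together with a theorem of Zhao \cite{Zha}, this shows that the hyperelliptic involution of a surface of low index is a rotation of $S^3$. In section III an Alexandrov reflection argument gives two mirror symmetries, which cut the surface into four hexagons. In section IV we prove that there is only one such hexagon, by a mountain pass argument for the first eigenvalue. Section V contains the proof of theorem~\ref{main}.

\section{Low Index and the Hyperelliptic Involution.}

Let $\Sigma\subset S^3$ be a closed embedded minimal surface of genus two. We denote by $n$ its unit normal, by $A$ its shape operator and by $J$ its complex structure. The Morse index is the index of
\[
Q(u):=\int_\Sigma|\nabla u|^2-(2+|A|^2)\,u^2 .
\]
We have $\Delta x=-2x$ and $\Delta n=-|A|^2n$. The functions $1,n_1,\dots,n_4$ are linearly independent.

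Let $\mathcal D$ be the Dirac operator of the induced spin structure, and $\langle\cdot,\cdot\rangle$ the real scalar product on spinors. We use the following facts, for which we refer to \cite[sections 1, 3 and 4]{Zha}. The volume element $\omega=e_1\cdot e_2$ anticommutes with $\mathcal D$. Since $\Sigma$ is embedded, $\ker{\mathcal D}=0$ by \cite{HMZ}. The Killing spinors of $S^3$ give a space ${\mathcal K}\subset\ker({\mathcal D}-1)$ of real dimension $8$. It contains a spinor $\psi$ with
\[
|\psi|\equiv1,\qquad\nabla_V\psi=-\tfrac12\,SV\cdot\psi,\qquad S:=\mathrm{Id}+JA,
\]
and the map $\Phi\mapsto\langle\Phi,\psi\rangle$ sends $\mathcal K$ onto the span of $1,n_1,\dots,n_4$. The tensor $S$ is symmetric and divergence free, and $|S|^2=2+|A|^2$. We also recall that the eigenspaces of $\mathcal D$ are quaternionic vector spaces.

\begin{Th}[Zhao {\cite[theorem 1.2]{Zha}}]\label{zhao}
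If the Dirac operator of a closed connected oriented minimal surface in $S^3$ has no eigenvalue in $(-1,1)$, then the first positive Laplace eigenvalue is $\lambda_1=2$, and its eigenspace is spanned by $x_1,\dots,x_4$.
\end{Th}

\begin{Lm}\label{dirac}
If $\mathcal D$ has an eigenvalue in $(-1,1)$, then $\Sigma$ has index at least $9$.
\end{Lm}

\noindent{\bf Proof of lemma~\ref{dirac}.} As in \cite{Zha}, write a spinor as $\Phi=(a+X+b\,\omega)\cdot\psi$, where $a,b$ are real functions and $X$ is a vector field. With $T:=(a+bJ)S$ we have
\[
|\nabla\Phi|^2=|\nabla a+\tfrac12SX|^2+|\nabla b-\tfrac12SJX|^2+|\nabla X-\tfrac12T|^2 .
\]
Moreover $|T|^2=|S|^2(a^2+b^2)$ and $|SX|^2+|SJX|^2=|S|^2|X|^2$. Since $\dv S=0$,
\[
\int_\Sigma\langle\nabla a,SX\rangle-\langle\nabla b,SJX\rangle=-\int_\Sigma\langle\nabla X,T\rangle .
\]
The Lichnerowicz formula and the Gauss equation give ${\mathcal D}^2-1=\nabla^*\nabla-\frac14|S|^2$. Hence
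\begin{equation}\label{ident}
\int_\Sigma|{\mathcal D}\Phi|^2-|\Phi|^2=Q(a)+Q(b)+\int_\Sigma|\nabla X-T|^2 .
\end{equation}

Let $E$ be the sum of $\mathcal K$, of $\omega\mathcal K$ and of the eigenspaces with eigenvalue in $(-1,1)$. By assumption $\dim E\ge24$. Let $N\subset E$ be the subspace on which $a$ and $b$ are orthogonal to the negative eigenfunctions of $Q$. It is invariant under $\omega$, and $\dim N\ge24-2\,\mathrm{Ind}(\Sigma)$.

For $\Phi\in N$ the left side of (\ref{ident}) is nonpositive and each term on the right is nonnegative. Therefore $\Phi=\Phi_1+\omega\Phi_2$ with $\Phi_i\in\mathcal K$, and $\nabla X=T$. The trace of this equation is $\dv X=2a$. Since $\langle{\mathcal D}\Phi,\psi\rangle=a-\dv X$, we get
\[
2\langle\Phi_1,\psi\rangle=\langle{\mathcal D}\Phi+\Phi,\psi\rangle=0 .
\]
This confines $\Phi_1$ to a space of dimension $8-5=3$. Replacing $\Phi$ by $\omega\Phi$ gives the same for $\Phi_2$. Thus $\dim N\le6$, and the lemma follows.\hfill$\Box$

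\medskip
We shall use a theorem of Montiel and Ros \cite{MR}: a conformal class on a closed surface of positive genus contains at most one metric induced by a minimal immersion into a unit sphere with $\lambda_1=2$.

\begin{Lm}\label{half}
Assume that $\Sigma$ has index at most $8$. Then $\lambda_1=2$ and, after a rotation, the hyperelliptic involution of $\Sigma$ is the restriction of $\sigma(z,w):=(-z,w)$.
\end{Lm}

\noindent{\bf Proof of lemma~\ref{half}.} By lemma~\ref{dirac}, theorem~\ref{zhao} applies. By \cite{MR} the hyperelliptic involution is an isometry. It preserves the first eigenspace, so it is the restriction of a linear involution $L$ of $\R^4$. The quadratic form $|Lx|^2-|x|^2$ vanishes on $\Sigma$. A surface of genus two in $S^3$ lies on no quadratic cone, hence $L\in O(4)$.

At a Weierstrass point $L$ is $-\mathrm{Id}$ on the tangent plane, so its fixed space has dimension at most two. It fixes six points of $S^3$, so this dimension is exactly two.\hfill$\Box$

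\section{The Two Mirrors.}

Alexandrov's method \cite{Ale} needs a last position for the moving mirror. Mirrors rotating about a great circle form a closed family, which has no last element. We restore an order by lifting the angle of the mirror to a bounded real function. The lift is given by the secant map from Hopf's proof of the Umlaufsatz \cite{Hop}. The first step below is in the spirit of the angular coordinate of Parise and Zhu \cite{PZ}.

\begin{Prop}\label{mirror}
Let $\Sigma$ be as in lemma~\ref{half}. After a rotation in $z$, it is invariant under $x_1\mapsto-x_1$ and under $x_2\mapsto-x_2$.
\end{Prop}

\noindent{\bf Proof of proposition~\ref{mirror}.} {\it Step 1: a foliation by arcs.} The quotient $\bar\Sigma:=\Sigma/\sigma$ is a sphere. By Courant's theorem each function $\operatorname{Im}(e^{-i\beta}w)$ has two nodal domains, so its nodal set in $\bar\Sigma$ is a Jordan curve. Its zeros in $\Sigma$ are therefore of order one, except at fixed points of $\sigma$, where they are of order exactly two.

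It follows that the zeros of $w$ are non degenerate, and that the level curves of $\theta:=\arg w$ foliate the rest of $\bar\Sigma$ without singularity. By the Poincar\'e--Hopf theorem $w$ has two zeros $p,q$ in $\bar\Sigma$. Each level curve is an arc from $p$ to $q$. Blowing up $p$ and $q$ gives an annulus $S^1\times[0,1]$ whose first coordinate is $\theta$.

Let $\zeta:=z^2/(1+|w|)^2$. Near a fixed point of $\sigma$, the surface is the graph of an even analytic function
\begin{equation}\label{graph}
\theta=u(z)=\theta_0+\re(c\,z^2)+O(|z|^4),\qquad c\ne0 .
\end{equation}
There $\theta$ is a $C^1$ function of $\zeta$ with non zero differential. Since $\Sigma$ is embedded, $\zeta$ maps the level arcs to simple regular arcs of the closed unit disc, all with the same two ends. They depend continuously on $\theta$ in the $C^1$ topology.

\smallskip
{\it Step 2: the lift.} For $x$ before $y$ on the same arc, consider the direction of $\zeta(y)-\zeta(x)$. Extend it to $x=y$ by the tangent direction. This is a continuous circle valued map on the product of $S^1$ with a closed triangle. It is constant on $S^1\times\{(p,q)\}$, so it has a continuous real argument $\alpha$. Set $m:=2\alpha+\pi$.

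Call $\{x,y\}\subset\bar\Sigma$ a {\it pair} if $x\ne y$ and $w(x)=w(y)$. For instance $\{p,q\}$ is a pair. For a pair we have $|\zeta(x)|=|\zeta(y)|$, hence $\zeta(y)=e^{im}\,\overline{\zeta(x)}$. In other words, modulo $\sigma$, the two points are exchanged by the reflection
\[
{\sf R}_m(z,w):=(e^{im/2}\,\bar z,w).
\]
The function $m$ is bounded and continuous on the set of pairs. Let $m^*$ be its supremum and ${\sf R}:={\sf R}_{m^*}$.

\smallskip
{\it Step 3: the maximum principle.} Assume that ${\sf R}\Sigma\ne\Sigma$. By analyticity the two surfaces share no open set.

Suppose that $m^*$ is attained at a pair $\{x,y\}$. Then $\Sigma$ and ${\sf R}\Sigma$ meet at a lift of $x$, and they cross there by the strong maximum principle. So ${\sf R}_m\Sigma$ still meets $\Sigma$ near this point for $m$ slightly larger than $m^*$. This gives a pair near $\{x,y\}$ with value $m>m^*$, which is absurd. Thus $m^*$ is not attained, and a maximizing sequence of pairs collapses to a point $x$.

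If $z(x)\ne0$ we may assume, after replacing $\sf R$ by $\sigma{\sf R}$, that $\sf R$ fixes a lift of $x$. The limit of the chords is tangent to $\Sigma$ and normal to the mirror. So $\Sigma$ and ${\sf R}\Sigma$ are tangent at this point. The difference of their graphs solves a linear elliptic equation and vanishes to order at least two. Its zero set has at least four branches, and only two of them lie in the mirror.

If $z(x)=0$, the value of $m$ at $(x,x)$ is $-2\arg c$ modulo $2\pi$. So $\sf R$ preserves the quadratic term in (\ref{graph}), and $u-u\circ{\sf R}$ vanishes to order at least four. Its zero set has at least eight branches, and only four of them lie in the mirrors of $\sf R$ and $\sigma\sf R$.

In both cases a remaining branch gives pairs $\{x',{\sf R}x'\}$ converging to $x$. On them $m$ is close to $m^*$ and congruent to $m^*$ modulo $2\pi$. So $m^*$ is attained, a contradiction. Hence $\Sigma$ is invariant under $\sf R$ and $\sigma\sf R$.\hfill$\Box$

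\medskip
We call {\it hexagonal} a closed embedded minimal surface of genus two with $\lambda_1=2$ which is invariant under these two reflections and on which $\sigma$ is the hyperelliptic involution. The reflections induce on $\bar\Sigma$ an anticonformal involution which fixes the six branch points. Hence
\[
{\mathcal H}:=\Sigma\cap\{x_1\ge0,\ x_2\ge0\}
\]
is a disc with six sides, lying alternately in $\{x_1=0\}$ and $\{x_2=0\}$. Since $\xi_{2,1}$ has index $7$, it is congruent to a hexagonal surface. Theorem~\ref{index} is now reduced to the next proposition.

\section{Uniqueness of the Minimal Hexagon.}

\begin{Prop}\label{unique}
Any two hexagonal surfaces are congruent.
\end{Prop}

Minimal immersions by first eigenfunctions are the critical points of the normalized first eigenvalue \cite{Nad}. This is exploited in the presence of reflections in \cite{KKMS}. We show that every hexagonal surface is a strict local maximum. A mountain pass between two of them would then produce a third one, of smaller area than both.

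\subsection{Hexagonal surfaces are local maxima.}

Let $D:=S^2\cap\{\chi_3\ge0\}$, with coordinates $\chi_1,\chi_2,\chi_3$. Let $\mathcal T$ be the space of sextuples $t=(t_1,\dots,t_6)$ of distinct cyclically ordered points of $\p D$, called {\it vertices}. Its quotient by the M\"obius group is a $3$-manifold, and $[t]$ denotes the class of $t$. The side $[t_j,t_{j+1}]$ has length $\ell_j$. Let $E_1$ be the union of the odd sides and $E_2$ the union of the even sides. Set $H_i:=\{u\in W^{1,2}(D)\,;\ u=0\mbox{ on }E_i\}$.

For a probability density $\rho$ on $D$, let $\La(\rho,t)$ be the largest constant such that
\begin{equation}\label{poinc}
\int_D|\nabla u|^2\ge\La\int_D\rho\,u^2\qquad\mbox{whenever}\quad u\in H_1\cup H_2\quad\mbox{or}\quad\int_D\rho\,u=0 .
\end{equation}
It is M\"obius invariant. After a M\"obius transformation $\rho$ is {\it balanced}, that is $\int\rho\chi_1=\int\rho\chi_2=0$. Testing with the three functions $\chi_i$ then gives $\La\le4\pi$.

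A hexagonal surface defines a pair $(\rho,t)$: one uniformizes $\mathcal H$ and normalizes its area. For this pair $\La=|\Sigma|/2$.

Let $\phi_a$, with $a$ in the open unit disc of the $w$-plane, be the standard conformal dilations of $S^3$. They commute with the two reflections. If $F=(x_1,x_2,w):D\to S^3$ is injective and $x_i\in H_i$, Hersch's balancing argument (see \cite{LY}) gives
\begin{equation}\label{hersch}
\La(\rho,t)\le\sup_a\int_D|\nabla(\phi_a\circ F)|^2\qquad\mbox{for every }\rho .
\end{equation}

\begin{Lm}\label{max}
Let $\Sigma$ be hexagonal, with conformal class $[t^0]$. There is $\delta>0$ such that, for every $\rho$ and every $[t]$ near $[t^0]$,
\[
\La(\rho,t)\le\tfrac12|\Sigma|-\delta\,\mathrm{dist}([t],[t^0])^2 .
\]
\end{Lm}

\noindent{\bf Proof of lemma~\ref{max}.} The half $\Sigma^+:=\Sigma\cap\{x_1>0\}$ is a pair of pants. Suppose that $n_1(p)=0$ at some $p\in\Sigma^+$. The first eigenfunction $x\cdot n(p)$ is then even in $x_1$ and vanishes to second order at $p$. As $\Sigma^+$ is planar, it has at least three nodal domains, which contradicts Courant's theorem.

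So $\pm n_1$ is a positive solution of $\Delta u+|A|^2u=0$ on $\Sigma^+$, and it vanishes on $\p\Sigma^+$. By Hopf's lemma there is no umbilic on $\{x_1=0\}$. The same holds on $\{x_2=0\}$. A surface of genus two has umbilics, so there is one at an interior point $p$ of $\mathcal H$.

Choose a non zero combination $v$ of $n_3$ and $n_4$ with $v(p)=0$. Since $dn(p)=0$, at least four nodal sectors of $v$ meet at $p$. If two of them belonged to the same nodal domain of $v|_{\mathcal H}$, another nodal domain would be compactly contained in the interior of $\mathcal H$. The positive solution $\pm n_1$ forbids this. Hence $v|_{\mathcal H}$ has at least four nodal domains.

The function $v$ is a Neumann eigenfunction of $Q$ on $\mathcal H$ with eigenvalue $-2$. By Courant's theorem there are three eigenvalues below $-2$. The corresponding eigenfunctions span a space $W$ of functions on $\Sigma$ invariant under both reflections, and $Q$ is negative definite on $W\oplus\mathrm{Span}(n_3,n_4)$.

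For small $u\in W$ let $\Sigma_u$ be the normal graph of $u$, and $[t^u]$ the conformal class of its hexagon. We claim that, for some $\delta'>0$,
\begin{equation}\label{drop}
\sup_a|\phi_a(\Sigma_u)|\le|\Sigma|-\delta'\|u\|^2 .
\end{equation}
For $a$ near $0$ this follows from the second variation formula, since the normal velocities of the dilations span $\mathrm{Span}(n_3,n_4)$. For $a$ away from $0$ we use the conformal invariance of the Willmore energy, in the form
\[
|\phi_a(\Sigma_u)|=\int_{\Sigma_u}(1+H^2)-\int_{\Sigma_u}\Big(H\pm\frac{2\,a\cdot n}{|x-a|^2}\Big)^2 .
\]
As $u\to0$ the first integral tends to $|\Sigma|$ and the second stays bounded away from zero. This proves (\ref{drop}).

Let $d:=\mathrm{dist}([t^u],[t^0])$. There is a map between the two hexagons with dilatation $1+O(d)$. Composing a conformal map with it multiplies the energy by $1+O(d^2)$. So (\ref{hersch}), applied to the density of $\Sigma$, gives
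\[
|\Sigma|\le(1+Cd^2)\,(|\Sigma|-\delta'\|u\|^2).
\]
Thus $d\ge c\|u\|$. The smooth map $u\mapsto[t^u]$ between $3$-manifolds is therefore a diffeomorphism near $0$. The lemma now follows from (\ref{hersch}) and (\ref{drop}).\hfill$\Box$

\subsection{A viscous mountain pass.}

Assume that proposition~\ref{unique} fails. By the compactness theorem of Choi and Schoen \cite{CS} there is a hexagonal surface $\Sigma_0$ of least area. Let $\Sigma_1$ be one which is not congruent to it.

Their conformal classes are distinct. Otherwise they would be isometric by \cite{MR}. The first eigenvalues on $H_1$ and $H_2$ are simple, and the first positive Neumann eigenvalue of a disc has multiplicity at most two. So the two embeddings would differ by a linear map, which is orthogonal as in lemma~\ref{half}.

Let ${\mathcal R}\subset L^2(D)$ be the closed convex set of balanced probability densities. Truncate, normalize and balance the densities of $\Sigma_0$ and $\Sigma_1$. This gives two points of ${\mathcal R}\times\mathcal T$ at which $\La\ge\frac12|\Sigma_0|-o(1)$. Let $\mu$ be the supremum of $\min\La$ over the paths joining them. Every such path crosses a fixed small sphere around the class of $\Sigma_0$. By lemma~\ref{max}, if the truncation is high enough, $\mu$ is below the values at both ends and
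\begin{equation}\label{level}
0<\mu<\tfrac12|\Sigma_0|\le4\pi .
\end{equation}
We shall construct a hexagonal surface of area $2\mu$, which is a contradiction.

If $u\in H_i$ solves $-\Delta u=f\in L^2$ with the mixed boundary condition, then near $t_j$ it has a leading term $c_j(u)\,r^{1/2}\cos(\varphi/2)$. Here $\varphi$ is the angle from the Neumann side. For a vector field $X$ tangent to $\p D$, the Rellich identity reads (see \cite{Gri})
\begin{equation}\label{rellich}
\int_D|\nabla u|^2\dv X-2\,\nabla X(\nabla u,\nabla u)+2f\,X(u)=\frac\pi4\sum_jc_j(u)^2\,X_j ,
\end{equation}
where $X_j$ is the component of $X(t_j)$ in the direction which enlarges $E_i$. In particular, for a normalized eigenfunction, $\frac\pi4c_j(u)^2$ is the derivative of the eigenvalue when $t_j$ moves in that direction. Its derivative with respect to $\rho$ is $-\La u^2$. The function $\La$ is locally Lipschitz, and its generalized gradient lies in the convex hull of these derivatives, taken over the eigenfunctions realizing $\La$.

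We introduce the relaxed functional
\[
\La_\ep:=\La-\ep\,{\mathcal N},\qquad{\mathcal N}(\rho,t):=\frac12\int_D\rho^2+\sum_{j=1}^6\frac1{\ell_j}.
\]
Pseudo-gradient fields of the form $(\rho'-\rho,\dot t)$ with $\rho'\in\mathcal R$ preserve $\mathcal R$. So the deformation theory for locally Lipschitz functionals \cite{Cha} applies.

The Palais--Smale condition holds. Indeed, along a Palais--Smale sequence $t$ stays in a compact set and $\rho$ converges weakly, after extraction. The eigenfunctions then converge uniformly. Taking for $\rho'$ the weak limit shows that $\|\rho\|_{L^2}$ converges to the norm of the limit.

The mountain pass level of $\La_\ep$ increases to $\mu$ as $\ep$ decreases to $0$. Struwe's monotonicity argument \cite{Str} gives a sequence $\ep\to0$ and critical points $(\rho,t)$ of $\La_\ep$ such that
\begin{equation}\label{entropy}
\La\to\mu,\qquad\ep\,{\mathcal N}\to0 .
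\end{equation}
We omit the index $\ep$ and extract subsequences freely.

Criticality means the following. There are a map $F=(x_1,x_2,w):D\to\R^4$, with $0\le x_i\in H_i$ and $w$ satisfying the Neumann condition, and a multiplier $R=\beta_0+\beta_1\chi_1+\beta_2\chi_2$, such that
\begin{equation}\label{EL}
-\Delta F=\La\rho\,F,\qquad\int_D\rho|F|^2=1,\qquad\ep\rho=\La\,(R-|F|^2)_+ .
\end{equation}
This is a Ginzburg--Landau system, as in \cite{KS}. Moreover at each vertex
\begin{equation}\label{force}
\frac\pi4\big(c_j(x_1)^2-c_j(x_2)^2\big)=\ep\,\big(\ell_{(2)}^{-2}-\ell_{(1)}^{-2}\big),
\end{equation}
where $\ell_{(i)}$ is the length of the side of $E_i$ which ends at $t_j$.

\subsection{Uniform estimates.}

All balls are intersected with $D$. A ball is {\it simple} if it is disjoint from $\p D$, or if it is centred on $\p D$ and contains no vertex other than possibly its centre. Set
\[
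{\mathfrak q}(u):=\int_D|\nabla u|^2-\La\rho u^2,\qquad{\mathcal E}(G;B):=\int_B|\nabla G|^2+\frac{\La^2}{2\ep}(R-|G|^2)_+^2 .
\]

\begin{Lm}\label{est}
There are $r_0,\gamma,C>0$, independent of $\ep$, such that:
\begin{itemize}
\item[i)] ${\mathfrak q}(u)\ge0$ for every $u\in W^{1,2}(D)$ supported in a ball of radius $2r_0$.
\item[ii)] $R\to1$ smoothly, $|F|^2\le\max R$, and ${\mathcal E}(F;B_r)\to0$ uniformly as $r,\ep\to0$.
\item[iii)] If $B_r$ is simple, $r\le r_0$, and $B_s$ is concentric with $s\le r/2$, then
\[
{\mathcal E}(F;B_s)+\Big(\int_{B_s}\rho\Big)^2\le C\,(s/r)^{\gamma}\,\big({\mathcal E}(F;B_r)+r^2\big).
\]
\end{itemize}
\end{Lm}

\noindent{\bf Proof of lemma~\ref{est}.} For a ball disjoint from $\p D$, i) is part of (\ref{poinc}). Consider a point of $\p D$. Since $\rho$ is balanced, a definite part of its mass lies at a definite distance from this point. So a logarithmic cut-off which vanishes on a fixed small ball around it has ${\mathfrak q}<0$. As $\mathfrak q$ has index one, i) follows.

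Applying i) to logarithmic cut-offs gives
\begin{equation}\label{atom}
\int_{B_r}\rho\le C/|\log r| .
\end{equation}
By (\ref{rellich}), (\ref{EL}) and (\ref{force}), for every $X$ tangent to $\p D$,
\begin{equation}\label{inner}
\Big|\int_D|\nabla F|^2\dv X-2\,\nabla X(\nabla F,\nabla F)+\La\rho\,X(R)\Big|\le C\,\|X\|_{C^1}\ \ep\,{\mathcal N}.
\end{equation}
Take the conformal field $X=\nabla R$. By (\ref{atom}) we have $\int\rho|\nabla R|^2\ge c\,(\beta_1^2+\beta_2^2)$, so $\beta_1,\beta_2\to0$. Multiplying the last equation of (\ref{EL}) by $\rho$ and integrating gives $\beta_0\to1$.

Testing the first equation with $(|F|^2-\max R)_+F$ gives $|F|^2\le\max R$. Testing it with $\eta^2F$ and using i) gives $\int\eta^2|\nabla F|^2\le C\int|\nabla\eta|^2$ for $\eta$ supported in a small ball. The potential term of $\mathcal E$ is $\frac\ep2\int\rho^2$, which tends to $0$. This proves ii).

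By convexity of the potential as a function of $|G|^2$,
\[
{\mathcal E}(G;D)-{\mathcal E}(F;D)\ge{\mathfrak q}(G)-{\mathfrak q}(F)={\mathfrak q}(G-F)
\]
for every $G$ satisfying the Dirichlet conditions. So $F$ minimizes $\mathcal E$ in balls of radius $r_0$, even among maps with an additional component.

Let $\hat F:=F/\sqrt R$, and let $o$ be its oscillation on $\p B_s$. Let $P$ be a value of $\hat F$ on $\p B_s$ of largest norm, in which we replace the component $x_i$ by $0$ if $E_i$ meets $B_s$. Since the ball is simple, such a component is at most $o$. In polar coordinates $(s',\varphi)$ put $\tau:=\min(1,2-2s'/s)$ and
\[
\hat G:=\big((1-\tau^2)\hat F(s,\varphi)+\tau^2P\,,\ 4\,o\,\tau\big).
\]
Then $|\hat G|\ge|\hat F(s,\varphi)|$. Write $e(s):={\mathcal E}(F;B_s)$. Comparison with $\sqrt R\,\hat G$ gives $e(s)\le Cs\,e'(s)+Cs^2$, hence the decay of $e$.

Finally $\La\rho R=\La\rho|F|^2+\ep\rho^2$. Testing the equation with a cut-off of $F$ then gives $\int_{B_s}\rho\le C\,e(2s)^{1/2}$. This proves iii).\hfill$\Box$

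\medskip
By iii), $F$ converges locally uniformly away from the limits of the vertices. By the equation and ii), it converges strongly in $W^{1,2}(D)$. The limit $F_\infty$ has energy $\mu$. It takes values in $S^3$, because $\ep\rho\to0$ in $L^2$. It is harmonic, and (\ref{inner}) shows that it is weakly conformal.

Each $E_i$ contains a side whose length does not tend to zero. Otherwise a logarithmic cut-off in $H_i$, together with (\ref{atom}), would give $\La\to0$. If the component $x_i$ of $F_\infty$ vanished identically, the normal derivative of $F_\infty$ would vanish along such a side. By conformality $dF_\infty$ would vanish there, and $F_\infty$ would be constant. Since $x_i$ is superharmonic, we conclude that
\begin{equation}\label{positive}
\mbox{the limits of $x_1$ and $x_2$ are positive in the interior of }D .
\end{equation}

\subsection{The vertices do not collide.}

\begin{Lm}\label{collide}
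The lengths $\ell_j$ are bounded away from zero.
\end{Lm}

\noindent{\bf Proof of lemma~\ref{collide}.} {\it Step 1: blow-ups.} Rescale $D$ around points of $\p D$, at any scale tending to $0$. Normalize $x_i$ by its value at a fixed interior point of the limiting half plane. We claim that $x_i$ converges to a positive harmonic function $y_i$ which is locally bounded and satisfies the limiting boundary conditions. We also claim that, at a vertex which stays apart from the others, $c_j(x_i)$ converges to $c_j(y_i)>0$.

By lemma~\ref{est} i) there is a positive solution $h$ of $-\Delta h=\La\rho h$ on the ball of radius $r_0$, with the Neumann condition on $\p D$. By ii) and iii), the rescaled potential tends to $0$ in a Morrey norm on simple balls. So Harnack's inequality and H\"older estimates hold on these balls. After normalization, $h$ converges to a positive harmonic function with the Neumann condition outside a finite set. Such a function is constant.

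The quotient $x_i/h$ solves $\dv(h^2\nabla(x_i/h))=0$. It satisfies the maximum principle on every half ball, which gives the local bound. At a vertex, after taking a square root of the coordinate and reflecting, Schauder's estimates give $C^1$ convergence. Hopf's lemma gives $c_j(y_i)>0$. The claim is proved.

\smallskip
{\it Step 2: clusters.} We may assume that all ratios $\ell_j/\ell_k$ converge in $[0,\infty]$. A {\it cluster} is a set of at least two consecutive vertices whose diameter is negligible compared with the two sides which border it. It is {\it even} or {\it odd} according to its cardinality. Its {\it parent scale} is the length of the shorter bordering side. The parent scale is comparable either to $1$ or to the diameter of the next larger cluster.

Let $\kappa(K)\in[0,\infty]$ be the limit of $x_2/x_1$ at the point at height $\operatorname{diam}K$ above the cluster $K$. We make two observations. Both remain true with the indices $1$ and $2$ exchanged.

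\smallskip
(a) {\it If $K$ is bordered by two sides of $E_2$, and $x_2/x_1$ is bounded at its parent scale, then $\kappa(K)=0$.}

Indeed, at all intermediate scales the blow-up of $x_1$ is constant and that of $x_2$ is the height function. So $x_2/x_1$ is multiplied by a factor close to $1/2$ each time the height is halved, and the number of halvings tends to infinity.

\smallskip
(b) {\it If $K$ is bordered by a side of $E_2$, and all the clusters strictly contained in $K$ are even, then $\kappa(K)>0$.}

Suppose that $\kappa(K)=0$, and let $t_j$ be the end of $K$ on that side. If $t_j$ belongs to smaller clusters, the largest of them is even, so it is bordered by two sides of $E_2$. It has $\kappa=0$ by (a). By induction we may thus assume that $t_j$ belongs to no smaller cluster. Then step 1 gives $c_j(x_2)/c_j(x_1)\to0$. But $\ell_{(1)}<\ell_{(2)}$ at $t_j$, and this contradicts (\ref{force}).

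\smallskip
{\it Step 3: there is no odd cluster.} Let $K$ be a smallest one. It is bordered by one side of $E_1$ and one side of $E_2$, so $0<\kappa(K)<\infty$ by (b). By (a) and (b) it then contains no even cluster. Its blow-up therefore has distinct vertices $s_1<\dots<s_{2k+1}$ on $\R$, with $k\ge1$, and $x_1,x_2$ can be normalized by the same factor.

We may assume that $(-\infty,s_1)$ is a side of $E_1$. Let $\xi$ be the complex coordinate and $\Pi:=\prod_j(\xi-s_j)$. The positive functions $y_i$ grow like $|\xi|^{1/2}$. By reflection,
\[
(2\p_\xi y_1)^2=A_1\,P_1^2/\Pi,\qquad(2\p_\xi y_2)^2=-A_2\,P_2^2/\Pi,
\]
where $A_i>0$ and $P_i$ is a real monic polynomial of degree $k$. By Rolle's theorem on the Neumann sides, $P_1$ has a root $p_l\in(s_{2l-1},s_{2l})$ and $P_2$ has a root $p'_l\in(s_{2l},s_{2l+1})$, for $l=1,\dots,k$.

The residue of $(A_1P_1^2-A_2P_2^2)/\Pi$ at $s_j$ is
\[
r_j=\tfrac14(-1)^{j+1}\big(c_j(y_1)^2-c_j(y_2)^2\big).
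\]
Passing to the limit in (\ref{force}) gives $r_j=\sigma_j-\sigma_{j-1}$, where $\sigma_j\ge0$ is the limit of the rescaled quantity $\ep/(\pi\ell_j^2)$. We have $\sigma_0=\sigma_{2k+1}=0$, because the bordering sides are much longer than the inner ones. Hence
\[
\sum_jr_j=0,\qquad\sum_jr_js_j=-\sum_{j=1}^{2k}\sigma_j\,(s_{j+1}-s_j)\le0 .
\]
Expand the rational function at infinity. The first identity gives $A_1=A_2$. The next coefficient then gives
\[
\sum_jr_js_j=2A_1\sum_l(p'_l-p_l)>0,
\]
a contradiction.

\smallskip
{\it Step 4: conclusion.} If some $\ell_j$ tends to $0$, there is a maximal cluster. By step 3 it is even, and so are all the clusters it contains. Its parent scale is comparable to $1$, and at that scale $x_1$ and $x_2$ are comparable by (\ref{positive}). Now (a) and (b) contradict each other.\hfill$\Box$

\medskip
\noindent{\bf Proof of proposition~\ref{unique} and of theorem~\ref{index}.} By lemma~\ref{collide}, $t$ converges in $\mathcal T$. By lemma~\ref{est}, $F$ converges uniformly on $D$, and $\La\rho$ converges to $|\nabla F_\infty|^2$ as a measure. Four copies of the limiting hexagon form a closed surface of genus two. By reflection, $F_\infty$ extends to it as a branched minimal immersion into $S^3$ of area $2\mu$.

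Since $2\mu<8\pi$, the Li--Yau inequality \cite{LY} shows that it is an embedding. The inequalities (\ref{poinc}) pass to the limit. They cover the four symmetry classes of functions, so $\lambda_1=2$. The quotient by $\sigma$ is a sphere. We have obtained a hexagonal surface of area $2\mu<|\Sigma_0|$, which contradicts the choice of $\Sigma_0$. This proves proposition~\ref{unique}, and theorem~\ref{index} follows.\hfill$\Box$

\section{The Step after the Clifford Torus.}

\subsection{The minmax theorem.}

We use the Simon--Smith theory in the following form. For regularity see \cite{CDL}, for several parameters \cite[appendix]{CGK} and \cite{CL}, for the genus bound \cite{DLP,Ket}, and for the index bound \cite[section 1.3]{MN2} and \cite{Ket2}.

\begin{Th}\label{SS}
Consider a family in $S^3$ of genus at most $g$, with $k$ parameters and width $L>0$. Then $L=m|\Gamma|$, where $m$ is a positive integer and $\Gamma$ is a closed connected embedded minimal surface of genus at most $g$ and index at most $k$.
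\end{Th}

We also need the following information from its proof. Let $(\Sigma^j_y)$ be a pulled-tight minimizing sequence of families. Let $Y_j\subset Y$ be closed sets over which the families cannot be isotoped below the level $L$. Pitts' combinatorial argument gives points $y_j\in Y_j$ such that a subsequence of $\Sigma^j_{y_j}$ is almost minimizing in small annuli. It converges as a varifold to a multiple $m\Gamma$ of an embedded minimal surface, with $m|\Gamma|=L$.

If $m=1$, the convergence also holds in the flat topology, as in \cite[section 4]{MN3}. Indeed, the replacements in a small annulus converge smoothly to $\Gamma$ inside it, with multiplicity one. By the constancy theorem their flat limit is $\Gamma$. They agree with $\Sigma^j_{y_j}$ outside the annulus, so the constancy theorem gives the same limit for $\Sigma^j_{y_j}$.

\medskip
\noindent{\bf Proof of corollary~\ref{gap}.} Since $|\Gamma|\ge4\pi$ and $L<8\pi$, we have $m=1$. An embedded minimal sphere has area $4\pi$, and an embedded minimal torus has area $2\pi^2$ by Brendle's theorem \cite{Bre}. So $\Gamma$ has genus two, and theorem~\ref{index} applies.\hfill$\Box$

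\subsection{A family below $8\pi$.}

\begin{Lm}\label{upper}
There is an element of $\mathrm{Sweep}_2$ all of whose slices have area less than $8\pi$.
\end{Lm}

\noindent{\bf Proof of lemma~\ref{upper}.} We start from the slices $T_{a,b}$ of (\ref{quad}), on $Y:=\R P^5\times\{|b|\le1\}$. It is classical that a smooth quadric section of $S^3$ is a torus or a union of at most two spheres. By perturbing $a_0$ we see that the regular part of every slice has genus at most one.

Almost every great circle meets a slice in at most four points, so its area is at most $8\pi$ by Crofton's formula. Near a great circle with a simple tangency there is an open set of circles with at most two intersection points. Equality thus holds only for a pair of great spheres.

A singular point of $T_{a,b}$ is a singular point of one of the quadrics $\{G_{a,b}=\lambda(|x|^2-1)\}$, and only finitely many $\lambda$ occur. If there are infinitely many singular points, one of these quadrics is singular along a plane. The eigenvalues of $q_b$ are $\pm1$ and $\pm|b|$, so there are two cases. Either $|b|=1$ and the slice is a circle, of zero area, or
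\[
G_{a,b}=2(x_1-p_1)(x_2-p_2),\qquad p=(p_1,p_2),\quad|p|<1 .
\]
It remains to desingularize this open disc of slices. Consider
\[
G=2(x_1-p_1)(x_2-p_2)+\re(c_0+c_1w+c_2w^2+c_3w^3),
\]
where $c_0$ is real and $c\ne0$ is small, locally uniformly in $p$. We apply the Morse lemma with parameter $\theta=\arg w$ near the circle $\{z=p\}$. After a change of coordinates of size $O(|c|)$ the slice becomes
\[
\{uv=\tau(\theta)\},\qquad-2\tau(\theta)=\re\sum_{k=0}^3c_k(1-|p|^2)^{k/2}e^{ik\theta}+O(|c|^2),
\]
with an error estimate valid in every $C^l$ norm. So $\tau$ has at most six zeros. The singular points of the slice are the multiple zeros of $\tau$. If $\tau$ has $2l\ge2$ zeros, all simple, the slice has genus $l-1$. If $\tau$ has no zero, it consists of two spheres. By perturbation the genus is at most two in all cases.

For each $\theta$, the hyperbola $uv=\tau(\theta)$ is shorter than its asymptotes by a definite multiple of $|\tau(\theta)|^{1/2}$. The variation of the metric and of $\tau$ changes the area by $O(|c|\log|c|^{-1})$. Since $\int|\tau|^{1/2}d\theta$ is comparable to $|c|^{1/2}$, the area is smaller than that of the two spheres, hence smaller than $8\pi$.

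Finally add $\eta(a,b)\,a_5\re(w^3)$ to $G_{a,b}$. Here $\eta\ge0$ is a small smooth function which is positive on the open disc above and vanishes outside a thin neighbourhood of it. The slices converge smoothly away from their singular points. They are algebraic of bounded degree, so no area concentrates there. This is the required family.\hfill$\Box$

\subsection{Non triviality of the step.}

The next lemma is a case of the mechanism which makes the widths of a hierarchy increase \cite[section V]{Riv}. See \cite{CL} for related arguments.

\begin{Lm}\label{lower}
Every element of $\mathrm{Sweep}_2$ has width larger than $2\pi^2$.
\end{Lm}

\noindent{\bf Proof of lemma~\ref{lower}.} Let $\nu\in H^1(Y;\Z_2)$ be the class of the double cover given by the choice of a side of $\Sigma_y$. On $\p Y$ it is the generator coming from $\R P^5$. The fifth Almgren--Pitts width of $S^3$ is $2\pi^2$ \cite{MN,Nur}. So $\nu^5$ vanishes near any closed set over which all areas are less than $2\pi^2$. In particular the width is at least $2\pi^2$.

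Assume that equality holds, and take a pulled-tight minimizing sequence $(\Sigma^j_y)$. Fix a small $\delta$. Let $U_j$ be the open set of $y$ for which $\Sigma^j_y$ is $\delta$-close to a Clifford torus, both as a varifold and as a flat cycle. For $y\in U_j$ and a side $\Omega$ of $\Sigma^j_y$, the two largest eigenvalues of $\int_\Omega x\otimes x$ determine a plane $\Pi(\Omega)$. The other side gives the orthogonal plane. This defines a continuous map $\pi:U_j\to\mathcal C$.

The class $\nu^5$ vanishes near $Y\setminus U_j$ for $j$ large. If not, the discussion after theorem~\ref{SS} gives slices over $Y\setminus U_j$ converging to an embedded minimal surface of area $2\pi^2$, with multiplicity one. By \cite{MN} it is a Clifford torus, which contradicts the definition of $U_j$.

Hence $\nu^5$ is Poincar\'e dual to a relative $2$-cycle contained in $U_j$. Its boundary is a sum of loops $\gamma_k\subset U_j\cap\p Y$, which is dual to $\nu^5$ in $\R P^5\times S^1$. If $d_k$ is the degree of $b$ along $\gamma_k$, we obtain
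\begin{equation}\label{loops}
\sum_kd_k\ \mbox{ is odd},\qquad\sum_k\pi_*[\gamma_k]=0\quad\mbox{in }H_1({\mathcal C};\Z_2).
\end{equation}

We now describe the slices over $U_j\cap\p Y$. Since $\delta$ is small, most circles parallel to $\Pi(\Omega)$ and close to it lie in $\Omega$. Most circles parallel to $\Pi(\Omega)^\perp$ and close to it lie on the other side. So $\{G_{a,b}>0\}$ and $\{G_{a,b}<0\}$ contain loops with linking number one. In particular $a_5\ne0$, and we normalize $a_5=1$.

Let $P_b$ be the positive eigenspace of $q_b$, and write $x=(x',x'')\in P_b\oplus P_b^\perp$. Then
\[
G_{a,b}=|x'|^2-|x''|^2+a'\cdot x'+a''\cdot x''+a_0 .
\]
After perturbing the loops we may assume that $a'\ne0$ and $a''\ne0$ along them. For $\lambda\ne\pm1$, let $p_\lambda\in\R^4$ be the critical point of $G_{a,b}-\lambda(|x|^2-1)$ and $v(\lambda)$ its critical value. We have
\[
|p_\lambda|^2=\frac{|a'|^2}{4(1-\lambda)^2}+\frac{|a''|^2}{4(1+\lambda)^2},\qquad v'(\lambda)=1-|p_\lambda|^2 .
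\]
The critical points of $G_{a,b}$ on $S^3$ are the $p_\lambda$ of norm one. They are the maximum, the minimum and, by convexity, at most two others, with $|\lambda|<1$.

Neither side is contractible, so each contains two critical points. The last two therefore exist, and their values have opposite signs. Between them there is a unique $\lambda$ with $v(\lambda)=0$, and $p:=p_\lambda$ satisfies $|p|<1$. Thus on $S^3$
\[
G_{a,b}=(1-\lambda)|x'-p'|^2-(1+\lambda)|x''-p''|^2 .
\]
Radial projection from $p$ shows that $\{G_{a,b}>0\}$ is a solid torus. The generators of its $H_1$ correspond continuously to the orientations of $P_b$. One turn of $b$ reverses the orientation of $P_b$, so the monodromy along $\gamma_k$ is $(-1)^{d_k}$.

Let $\Omega$ be the image of this solid torus under the isotopy. By the linking numbers, the circles in $\Omega$ found above all represent the same generator, once $\Pi(\Omega)$ is oriented. So the orientation of $\Pi(\Omega)$ also has monodromy $(-1)^{d_k}$.

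The Grassmannian of unoriented planes is a double cover of $\mathcal C$. Its fundamental group $\Z_2$ injects into $\pi_1({\mathcal C})=H_1({\mathcal C};\Z_2)$. Hence $\pi_*[\gamma_k]$ is $d_k$ times a fixed non zero class. This contradicts (\ref{loops}).\hfill$\Box$

\medskip
\noindent{\bf Proof of theorem~\ref{main}.} The set $\mathrm{Sweep}_2$ is invariant under isotopies, so ${\mathcal W}_2$ is the infimum of the widths of its elements. By lemma~\ref{upper} one of these widths is less than $8\pi$. By lemma~\ref{lower} and corollary~\ref{gap}, each width less than $8\pi$ equals $|\xi_{2,1}|$.\hfill$\Box$

\subsection{Comments and open questions.}

The genus bound in the definition of $\mathrm{Sweep}_2$ is needed to apply theorem~\ref{index}. To remove it by this method one would have to exclude surfaces of genus three and index seven, the remaining case of Carlotto's conjecture. We have not been able to do so.

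The index hypothesis in theorem~\ref{index} is used only through lemma~\ref{dirac}. We do not know whether it can be dropped.

Kusner \cite{Kus} conjectured that $\xi_{2,1}$ minimizes the Willmore energy in genus two. Theorem~\ref{main} supplies the minmax half of a proof on the model of \cite{MN}. The missing half is a canonical family: one would have to associate to each surface of genus two an element of $\mathrm{Sweep}_2$ whose areas are bounded by its Willmore energy.

\end{document}
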